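# From the Birkhoff-Gustavson normalization to the classification of isochronous potentials in $n$ degrees of freedom

Claude

*Autonomous unpublished manuscript*

**Abstract.** Uwano showed that a planar oscillator with a cubic perturbation can share its Birkhoff-Gustavson (BG) normal form up to degree 4 with a quartic one only under a Bertrand-Darboux condition. This theorem is extended to arbitrary potentials with an isotropic minimum, in any dimension and to any degree. The Bertrand-Darboux condition turns out to be the constant term of an associativity condition on a family of algebras. The full condition is then solved, which classifies the analytic isochronous potentials in every dimension. They are the orthogonal sums of potentials from four explicit families, two of which consist of indecomposable algebraic potentials in each dimension $n\ge3$.

## 1. Introduction

The Bertrand-Darboux theorem characterizes the planar potentials that have a second integral quadratic in the momenta. Uwano (2000) found that one branch of this condition arises from the BG-normalization (Gustavson 1966, Moser 1968). The isotropic oscillator perturbed by $c_1q_1^3+c_2q_1^2q_2+c_3q_1q_2^2+c_4q_2^3$ shares its normal form up to degree 4 with a quartic perturbation if and only if

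$$3(c_1c_3+c_2c_4)-(c_2^2+c_3^2)=0. \tag{1}$$

Both oscillators are then separable. Uwano (2003) proved the analogue for homogeneous perturbations of odd degree $d$ and of degree $2d-2$, which he had conjectured in the earlier paper. These results concern two degrees of freedom, a single homogeneous perturbation and the second order of perturbation theory.

The present paper removes all three restrictions. Theorem 3.3 determines, for every $n$ and $N$, all potentials on $\mathbf R^n$ that share their normal form up to degree $2N$ with a homogeneous perturbation of degree $2N$. For $n=N=2$ its condition is (1). Letting $N\to\infty$ leads to the inverse problem for the normal form of the harmonic oscillator itself, whose solutions are the isochronous potentials. Theorem 5.1, the main result, lists all of them.

For $n=1$, isochronous potentials are the shears of a parabola (Urabe 1961; see also Bolotin and MacKay 2003, Gorni and Zampieri 2012). Treschev (2026) describes all pairs of one-dimensional potentials with the same normal form. In the plane, polar-separable examples depending on an arbitrary function are known (Gonera and Kaszubska 2013, Gonera and Gonera 2019). I know of no earlier classification in arbitrary dimension.

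Section 2 attaches a family of algebras to a potential. Section 3 computes the first non-vanishing term of the normal form from these algebras. Section 4 constructs four families of isochronous potentials, and section 5 shows that there are no others. Section 6 contains remarks, and the appendix proves an injectivity lemma.

## 2. Setting-up the normal form and the shear decomposition

### 2.1. The normal form

Let $H=\frac12|p|^2+V(q)$, where $V=\frac12|q|^2+O(3)$ is real-analytic near $0\in\mathbf R^n$. Here $O(k)$ denotes terms of degree at least $k$. A formal canonical transformation tangent to the identity brings $H$ into a BG-normal form

$$G=H_0+G_4+G_6+\cdots,\qquad H_0=\tfrac12(|p|^2+|q|^2),\qquad \{H_0,G_{2k}\}=0 .$$

Write $\Xi_F$ for the Hamiltonian vector field of $F$, and put $\overline Q=\frac1{2\pi}\int_0^{2\pi}Q(q\cos t+p\sin t)\,dt$. Two standard facts will be used.

**(N1)** If $G=H_0+G_{2N}+O(2N+2)$, the time-$2\pi$ map is $\mathrm{id}+2\pi\,\Xi_{G_{2N}}+O(2N)$. This leading term is the same in all coordinates tangent to the identity, canonical or not.

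**(N2)** Adding $Q+O(2N+1)$ to $V$, with $Q$ homogeneous of degree $2N$, adds $\overline Q$ to $G_{2N}$ and leaves the lower terms unchanged.

Call $V$ *isochronous* if all solutions near the origin have period $2\pi$. By (N1) and analyticity, this is equivalent to $G=H_0$.

*Remark.* If all small non-constant solutions near an equilibrium have least period $2\pi$, the flow is a circle action. It is then conjugate to its linear part (Bochner 1945), so the Hessian of $V$ is the identity. Isotropy is therefore automatic in that case.

### 2.2. The shear decomposition

Consider the auxiliary Hamiltonian

$$h(X,m)=\tfrac12\{V(m+X)-V(m-X)\}=\langle X,m\rangle+O(3).$$

The origin is hyperbolic for $\dot X=h_m$, $\dot m=-h_X$. Its unstable manifold is analytic, Lagrangian, tangent to $m=0$ and contained in $h=0$. It is thus a graph $m=\nabla\Theta(X)$ with $\Theta=O(3)$.

The vector field is invariant under $X\mapsto-X$, so $\Theta$ is odd. The equation $h=0$ says that $V(X+\nabla\Theta)$ is even. This property determines $\Theta$: for odd $k$, the degree-$k$ part of $V(X+\nabla\Theta)$ is $k\Theta_k+V_k$ plus terms involving lower parts of $\Theta$. This proves the following lemma.

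**Lemma 2.1.** *There is a unique odd analytic $\Theta=O(3)$ such that, with $m=\nabla\Theta$, the function $U(X)=V(X+m(X))$ is even.*

### 2.3. The family of algebras

For a small real symmetric matrix $\Sigma$, define

$$f(\Sigma)=\sum_{k\ge1}\frac1{(2k)!}\,D^{2k+1}\Theta(0)[\,\cdot\,,\Sigma,\dots,\Sigma]\in\mathbf R^n ,$$

where each of the $k$ copies of $\Sigma$ fills two slots. The series converges by Cauchy's estimates, and $m(X)=f(XX^{\mathsf T})$. Put

$$a\circ b=Df(\Sigma)\big[\tfrac12(ab^{\mathsf T}+ba^{\mathsf T})\big],\qquad T_\Sigma(a,b,c)=\langle a\circ b,c\rangle .$$

The tensor $T_\Sigma$ is totally symmetric. Conversely, if $f$ is analytic, $f(0)=0$ and $T_\Sigma$ is totally symmetric, then all derivatives of $f$ are totally symmetric tensors. Such an $f$ comes from a unique odd $\Theta$.

The associator of the product $\circ$ is

$$R_\Sigma(a,b,c,d)=\langle a\circ c,b\circ d\rangle-\langle a\circ d,b\circ c\rangle=\langle(a\circ c)\circ b-a\circ(c\circ b),d\rangle .$$

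Let $R^{(k)}$ denote its part of degree $k$ in $\Sigma$.

If $R_\Sigma=0$, the symmetric operators $a\circ{}$ commute and have a common orthonormal eigenbasis. The product of two different basis vectors is a multiple of both, hence zero. This gives a known criterion.

**Lemma 2.2** (Boralevi et al 2017). *$R_\Sigma=0$ if and only if $T_\Sigma=\sum_i\lambda_i\,e_i^{\otimes3}$ with orthonormal $e_i$.*

The cubic part of $V$ is $-T_0(q,q,q)$. For $n=2$, the only independent component of $R_0$ is one ninth of the left-hand side of (1).

## 3. The degree-$2N$ problem

### 3.1. The first non-vanishing term of the normal form

Fix $N\ge2$ and assume

$$U=\tfrac12|X|^2+U_{2N}+O(2N+2),\qquad R=R^{(N-2)}+O(N-1). \tag{2}$$

For $N=2$ this always holds. For $x,y\in\mathbf R^n$ and $w\in\mathbf R^2$, put

$$\phi(w)=R^{(N-2)}_{xx^{\mathsf T}+yy^{\mathsf T}-vv^{\mathsf T}}(x,y,x,y),\qquad v=w_1x+w_2y. \tag{3}$$

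By (N2), $U_{2N}$ contributes $\overline{U_{2N}}$ to $G_{2N}$. We may therefore take $U=\frac12|X|^2$ in the computation.

**Step I: the equations of motion.** The matrix $Dm(X)$ is symmetric and acts as $2X\circ{}$, the product being taken at $\Sigma=XX^{\mathsf T}$. Hamilton's equations become

$$\dot X+2X\circ\dot X=p,\qquad \dot p+2X\circ\dot p=-X. \tag{4}$$

For $Z=X+ip$ they give

$$\dot Z+iZ=-2i\,\dot p\circ Z+\delta,\qquad \delta=-2(X\circ\dot X+\dot p\circ p). \tag{5}$$

Use (4) to replace $X$ in the first term of $\delta$ and $p$ in the second. The result is

$$\langle\delta,c\rangle=4R_{XX^{\mathsf T}}(\dot p,\dot X,X,c). \tag{6}$$

In particular $\delta=O(2N-1)$.

**Step II: adapted coordinates.** Take independent variables $v\in\mathbf R^n$ and $\zeta=x+iy\in\mathbf C^n$, with $(x,y)$ canonical. For a constant vector $a$ define

$$F_a=\langle a,f(xx^{\mathsf T}+yy^{\mathsf T}-vv^{\mathsf T})\rangle,\qquad \mathcal D_a=\langle a,\partial_v\rangle+\Xi_{F_a}.$$

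The field $\Xi_{F_a}$ is $\dot\zeta=-2i\,a\circ\zeta$. Since $\langle a,\partial_v\rangle F_b=-2T(a,b,v)$ is symmetric in $a$ and $b$,

$$[\mathcal D_a,\mathcal D_b]=\Xi_{\mathcal F_{ab}},\qquad \mathcal F_{ab}=\{F_b,F_a\}=-4R(a,b,x,y). \tag{7}$$

Here $R$ is evaluated at $xx^{\mathsf T}+yy^{\mathsf T}-vv^{\mathsf T}$. Let $\mathcal F^0_{ab}$ be the part of degree $2N-2$ of $\mathcal F_{ab}$; there are no lower terms.

Transport $\zeta$ by the fields $\mathcal D_a$ along the straight segment from $v$ to $0$, and call the result $\Phi(v,\zeta)$. Then $\Phi=\zeta+O(2)$ and $\sum_jv_j\mathcal D_j\Phi=0$, where $j$ runs over the coordinate directions. Applying $\mathcal D_b$ to the last identity gives

$$\Big(1+\sum_jv_j\mathcal D_j\Big)\mathcal D_b\Phi=\sum_jv_j\,\Xi_{\mathcal F_{jb}}\Phi=O(2N-2).$$

The operator on the left is $1+\langle v,\partial_v\rangle$ plus terms that raise the degree. Hence $\mathcal D_b\Phi=\psi_b+O(2N-1)$, with $\psi_b$ homogeneous of degree $2N-2$. Applying (7) to $\Phi$ and keeping degree $2N-3$, we obtain

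$$\langle a,\partial_v\rangle\psi_b-\langle b,\partial_v\rangle\psi_a=\Xi_{\mathcal F^0_{ab}}\zeta . \tag{8}$$

**Step III: the time-$2\pi$ map.** Along a solution put $v=p(t)$ and $\zeta=e^{it}Z(t)$. The argument of $f$ in $F_a$ is then $XX^{\mathsf T}$, and (5) gives

$$\frac{d\Phi}{dt}=\psi_{\dot p}+e^{it}\delta+O(2N). \tag{9}$$

The functions $\Phi(p,Z)$ are coordinates tangent to $q+ip$. In these coordinates, by (9), the time-$2\pi$ map is $\mathrm{id}+\Delta+O(2N)$ with $\Delta$ homogeneous of degree $2N-1$. By (N1), $G_4=\dots=G_{2N-2}=0$ and $\Delta=2\pi\,\Xi_{G_{2N}}$.

To compute $\Delta$ it suffices to insert the harmonic motion into (9). For that motion $\zeta=x+iy$ is constant and $v=w_1x+w_2y$ with $w=(-\sin t,\cos t)$.

Apply the functional $\ell(\cdot)=-\mathrm{Im}(\bar\zeta^{\mathsf T}\,\cdot\,)$, which satisfies $\ell(\Xi_F)=(\langle x,\partial_x\rangle+\langle y,\partial_y\rangle)F$. Euler's identity gives $\ell(\Delta)=4\pi N\,G_{2N}$.

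By Stokes' theorem, (8) and the homogeneity of $\mathcal F^0_{ab}$ in $(v,\zeta)$, the first term of (9) contributes

$$-4\int_{|w|\le1}\big(2N-2-\langle w,\partial_w\rangle\big)\phi\,dw=-8N\int_{|w|\le1}\phi\,dw+4\int_0^{2\pi}\phi(w(t))\,dt .$$

By (6) and $X\wedge p=x\wedge y$, the second term contributes

$$\int_0^{2\pi}\langle p,\delta\rangle\,dt=-4\int_0^{2\pi}\phi(w(t))\,dt .$$

The two boundary integrals cancel, and the computation is complete.

**Proposition 3.1.** *Under (2), $G=H_0+G_{2N}+O(2N+2)$, where*

$$G_{2N}(x,y)=\overline{U_{2N}}(x,y)-\frac2\pi\int_{|w|\le1}\phi(w)\,dw . \tag{10}$$

For example, take $V=\frac12|q|^2+q_1^2q_2$. Then (10) reads

$$G_4=-\tfrac5{18}\,\overline{q_1^4+4q_1^2q_2^2}+\tfrac29(q_1p_2-q_2p_1)^2,$$

which agrees with the Hénon-Heiles normal form at $\mu=0$ in Uwano (2000).

### 3.2. The Bertrand-Darboux condition at higher degrees

The two terms of (10) cannot cancel each other, as the appendix shows.

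**Lemma 3.2.** *Let $P$ be homogeneous of degree $2N$. If $\overline P=\frac2\pi\int_{|w|\le1}\phi\,dw$ for all $x,y$, then $P=0$ and $R^{(N-2)}=0$.*

Let $Q$ be homogeneous of degree $2N$, possibly zero. The potential $\frac12|q|^2+Q$ has normal form $H_0+\overline Q+O(2N+2)$. Suppose that $V$ shares it up to degree $2N$.

Condition (2) holds with $2$ in place of $N$. If it holds for some $N'<N$, then $G_{2N'}=0$ and Lemma 3.2 give $U_{2N'}=0$ and $R^{(N'-2)}=0$. So it holds for $N'+1$. At $N'=N$ the same lemma applies with $P=U_{2N}-Q$. Proposition 3.1 supplies the converse.

**Theorem 3.3.** *For any $n\ge1$ and $N\ge2$, the potential $V$ shares its BG-normal form up to degree $2N$ with $\frac12|q|^2+Q$ if and only if*

$$U=\tfrac12|X|^2+Q+O(2N+2)\qquad\text{and}\qquad R_\Sigma=O(N-1).$$

*In particular, $V$ is isochronous if and only if $U=\frac12|X|^2$ and $R_\Sigma=0$ for all small $\Sigma$.*

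The first statement involves only a finite jet, so it also holds for smooth and formal potentials.

## 4. Example: four families of isochronous potentials

Each map $f$ below defines a potential by

$$V(q)=\tfrac12|X|^2,\qquad q=X+f(XX^{\mathsf T}). \tag{11}$$

For $b\in\mathbf R^n$ and $s\in\mathbf R$, write

$$Y(\Sigma,m)=\Sigma-bm^{\mathsf T}-mb^{\mathsf T}-s\,mm^{\mathsf T}.$$

In the implicit definitions, $m=f(\Sigma)$ is the solution near $m=0$.

**(R) Ruled potentials, $n\ge1$.** Take any analytic function $g(u)$ and any analytic unit vector $e(u)$. Put

$$f(\Sigma)=\int_0^ug(\tau)e(\tau)\,d\tau,\qquad\text{where } u=\Sigma(e(u),e(u)).$$

For $n=1$ these are Urabe's potentials. For $g=0$ we get the harmonic oscillator.

**(P) Planar potentials, $n=2$.** Take a regular analytic curve $\gamma$ through $0$ in the plane of traceless symmetric $2\times2$ matrices, with $\gamma'(0)(b,b)\ne0$. Define $m$ by $Y(\Sigma,m)\in\gamma$.

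**(E) Euclidean isospectral potentials, $n\ge3$.** Take a symmetric matrix $C$ with simple spectrum, none of whose eigenvectors is orthogonal to $b$. Define $m$ by

$$\operatorname{spec}\big(C+Y(\Sigma,m)\big)=\operatorname{spec}C .$$

**(S) Spherical isospectral potentials, $n\ge3$.** Take a vector $o\ne0$ and a symmetric matrix $C$. Suppose that the quadratic form $C|_{o^\perp}$ has simple spectrum and that none of its eigenvectors is orthogonal to $Co$. Define $m$ by

$$|m-o|=|o|,\qquad \operatorname{spec}\,(C+\Sigma)|_{(m-o)^\perp}=\operatorname{spec}\,C|_{o^\perp}.$$

We check that these potentials are isochronous. In case (R), differentiation shows that $T_\Sigma$ is a multiple of $e(u)^{\otimes3}$.

In case (P), let $e_1,e_2$ be the unit null vectors of the tangent to $\gamma$. They are orthogonal because the tangent is traceless. In cases (E) and (S), let $e_i$ be unit eigenvectors of the quadratic form whose spectrum is prescribed. In all three cases the linearized defining equations are

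$$d\Sigma(e_i,e_i)=\mu_i\langle e_i,dm\rangle , \tag{12}$$

together with $dm\perp m-o$ in case (S). The coefficients are

$$\mu_i=2\langle b+sm,e_i\rangle\ \text{ in (P), (E)},\qquad \mu_i=2|o|^{-2}(C+\Sigma)(e_i,m-o)\ \text{ in (S)}.$$

The non-degeneracy hypotheses say exactly that every $\mu_i$ is non-zero at the origin. The implicit function theorem therefore defines $f$, and (12) gives $T_\Sigma=\sum_i\mu_i^{-1}e_i^{\otimes3}$. Lemma 2.2 and Theorem 3.3 now apply.

Next, suppose that a potential of type (E) or (S) is a sum of potentials on orthogonal subspaces $E$ and $E^\perp$. By Lemma 2.1, $\Theta$ and $T_\Sigma$ split in the same way. Each $e_i(\Sigma)$ then lies in one of the two subspaces.

Vary $\Sigma$ in the direction $e_ie_j^{\mathsf T}+e_je_i^{\mathsf T}$, with $i\ne j$. Then $dm=0$, and first-order perturbation theory gives $\langle de_i,e_j\rangle=1/(z_i-z_j)\neq0$, where the $z_i$ are the eigenvalues. So all $e_i$ lie in the same subspace, and so does the image of $f$. That image contains an open piece of $\mathbf R^n$ or of a hypersphere, so the splitting is trivial.

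**Theorem 4.1.** *The potentials (R), (P), (E) and (S) are isochronous. Those of types (E) and (S) are algebraic, and are not orthogonal sums of potentials in fewer variables.*

## 5. Extension: all isochronous potentials

Let $V$ be isochronous. By Theorem 3.3 it has the form (11), with $R_\Sigma=0$ on a ball $\mathcal B$ about $0$ in the operator norm.

### 5.1. The structure equations

Let $r$ be the maximal rank of $Df$ on $\mathcal B$. If $r=0$, then $V$ is harmonic, so assume $r\ge1$. Near a point of rank $r$, Lemma 2.2 gives

$$T_\Sigma=\sum_{i=1}^r\mu_i^{-1}e_i^{\otimes3}.$$

The $e_i$ and $\mu_i$ are analytic there, because the $e_i$ are eigenvectors for simple eigenvalues of $c\circ{}$ with $c$ generic. Complete the $e_i$ to an orthonormal frame. Indices $i,j,l$ will be at most $r$, the index $\alpha$ will exceed $r$, and $a,c$ are unrestricted. Put

$$de_a=\sum_c\omega_{ac}e_c,\qquad df=\sum_i\eta_ie_i,\qquad \mu=\sum_i\mu_ie_i,\qquad \nu_i=\langle d\mu,e_i\rangle,$$

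$$\pi=d\Sigma-\tfrac12(\mu\,df^{\mathsf T}+df\,\mu^{\mathsf T}),\qquad \pi_{ac}=\pi(e_a,e_c).$$

Since $\eta_i=\mu_i^{-1}d\Sigma(e_i,e_i)$, we have $\pi_{ii}=0$. The $\eta_i$ and the remaining $\pi_{ac}$ with $a\le c$ form a coframe on the space of symmetric matrices. Exterior differentiation gives

$$d\pi_{ij}=\sum_c(\omega_{ic}\wedge\pi_{jc}+\omega_{jc}\wedge\pi_{ic})-\tfrac12(\nu_i\wedge\eta_j+\nu_j\wedge\eta_i). \tag{13}$$

For $i=j$ this reads $\nu_i\wedge\eta_i=2\sum_{c\ne i}\omega_{ic}\wedge\pi_{ic}$. By Cartan's lemma, $\nu_i$ and $\omega_{ic}$ are combinations of $\eta_i$ and the forms $\pi_{ia}$.

Because $\omega_{ij}=-\omega_{ji}$, the form $\omega_{ij}$ is a multiple of $\pi_{ij}$. The normal part of $d^2f=0$ is $\sum_i\eta_i\wedge\omega_{i\alpha}=0$, so $\omega_{i\alpha}$ is a multiple of $\eta_i$. Consequently

$$\omega_{ij}=a_{ij}\pi_{ij},\qquad \sum_\alpha\omega_{i\alpha}e_\alpha=\eta_i\kappa_i,\qquad \nu_i=\sigma_i\eta_i-2\pi(e_i,\kappa_i), \tag{14}$$

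with functions $a_{ij}=-a_{ji}$ and $\sigma_i$, and vectors $\kappa_i$ orthogonal to $e_1,\dots,e_r$.

For $i\ne j$, substitute (14) into (13) and into $d\omega_{ij}=\sum_c\omega_{ic}\wedge\omega_{cj}$:

$$d\pi_{ij}=\sum_{l\ne i,j}(a_{il}-a_{jl})\,\pi_{il}\wedge\pi_{jl}-\tfrac12(\sigma_i-\sigma_j)\,\eta_i\wedge\eta_j+\eta_i\wedge\pi(\kappa_i-\kappa_j,e_j)+\eta_j\wedge\pi(\kappa_j-\kappa_i,e_i),$$

$$d\omega_{ij}=\sum_{l\ne i,j}a_{il}a_{lj}\,\pi_{il}\wedge\pi_{jl}-\langle\kappa_i,\kappa_j\rangle\,\eta_i\wedge\eta_j .$$

Compare coefficients in $d\omega_{ij}=da_{ij}\wedge\pi_{ij}+a_{ij}\,d\pi_{ij}$. For distinct $i,j,l$ we find

$$a_{ij}a_{jl}+a_{jl}a_{li}+a_{li}a_{ij}=0, \tag{15}$$

$$a_{ij}(\sigma_i-\sigma_j)=2\langle\kappa_i,\kappa_j\rangle,\qquad a_{ij}(\kappa_i-\kappa_j)=0, \tag{16}$$

$$da_{ij}\wedge\pi_{ij}=0. \tag{17}$$

### 5.2. Splitting into blocks

Shrink the open set so that each $a_{ij}$ is either identically zero or nowhere zero. By (15), the relation "$i=j$ or $a_{ij}\ne0$" is an equivalence relation.

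For a class $I$, (14) shows that $d(\sum_{i\in I}\eta_ie_i)$ takes values in the span of the $e_i$ with $i\in I$. These 2-forms add up to $d^2f=0$, so each vanishes. Hence locally $\sum_{i\in I}\eta_ie_i=df_I$, and the image of $f_I$ is a submanifold $M_I$ tangent to those $e_i$.

The map $(f_I)_I$ is a submersion to $\prod_IM_I$. After shrinking again, every tangent space of $M_I$ is therefore orthogonal to every tangent space of $M_J$ for $J\ne I$, as in Moore (1971). The tangent spaces of $M_I$ span a fixed subspace $E_I$, and these subspaces are mutually orthogonal.

Thus $T_\Sigma\in\bigoplus_IS^3E_I$ on an open set, and by analyticity on all of $\mathcal B$. It follows that $f$ takes values in $\bigoplus E_I$ and that its $E_I$-component depends only on $\Sigma|_{E_I}$. So $V$ is the sum of isochronous potentials on the $E_I$ and a harmonic potential on their orthogonal complement.

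By induction on $n$, we may assume that there is a single class $I$ and that $E_I=\mathbf R^n$.

### 5.3. Blocks of rank one

Let $r=1$. By (14), $de_1=\eta_1\kappa_1$, so $e_1$ is constant on the fibres of $f$. These fibres are therefore pieces of hyperplanes. By analyticity, whenever $T_{\Sigma_0}\ne0$, the map $f$ is constant on

$$\{\Sigma\in\mathcal B:\ \Sigma(e_1,e_1)=\Sigma_0(e_1,e_1)\},\qquad e_1=e_1(\Sigma_0).$$

This set contains a multiple of the identity matrix $\mathbf 1$. Since $f\not\equiv0$, it follows that $T_{u\mathbf 1}\not\equiv0$.

Dividing by the highest possible power of $u$, we can write $T_{u\mathbf 1}=g(u)e(u)^{\otimes3}$ near $u=0$, with $g$ and the unit vector $e$ analytic. Then $f(u\mathbf 1)=\int_0^uge\,d\tau$. For $g(u)\ne0$, the map $f$ takes this same value on the hyperplane $\Sigma(e(u),e(u))=u$. By continuity, $V$ is of type (R).

### 5.4. Blocks of higher rank

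Let $r\ge2$. All $a_{ij}$ are non-zero, and (15) says that $a_{ij}^{-1}+a_{jl}^{-1}+a_{li}^{-1}=0$. Hence there are distinct functions $z_i$, with $z_1=0$, such that

$$(z_i-z_j)\,\omega_{ij}=\pi_{ij},\qquad d(z_i-z_j)\wedge\pi_{ij}=0, \tag{18}$$

the second equation being (17).

By (16), all $\kappa_i$ equal one vector $\kappa$. The local image of $f$ is thus totally umbilic of dimension at least two, so it is open in an affine subspace or in a round sphere. Since $E_I=\mathbf R^n$, there are two cases.

**The flat case, $r=n$.** By (16) the $\sigma_i$ all equal one function $2s$, so $d\mu=2s\,df$. Then $ds\wedge\eta_i=0$ for all $i$, and $s$ is constant. Hence $\mu=2(b+sf)$ with constant $b$, and

$$\pi=dY,\qquad Y=Y(\Sigma,f(\Sigma)).$$

Suppose $n=2$. Since $\pi_{11}=\pi_{22}=0$, the form $dY$ is traceless and of rank at most one. Both properties extend to $\mathcal B$.

At $\Sigma=0$ we have $d\Sigma=dY+b\,df^{\mathsf T}+df\,b^{\mathsf T}$. So the image of $dY$ and the matrices $bc^{\mathsf T}+cb^{\mathsf T}$ together span all symmetric $2\times2$ matrices. It follows that $b\neq0$, that $dY$ has rank exactly one, and that $Y$ takes values in a regular analytic curve $\gamma$ whose tangent at $0$ is not of the form $bc^{\mathsf T}+cb^{\mathsf T}$. For a traceless matrix, this means $\gamma'(0)(b,b)\ne0$. So $V$ is of type (P).

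Suppose $n\ge3$. The forms $d(z_i-z_j)$, $d(z_j-z_l)$, $d(z_l-z_i)$ add up to zero and are multiples of the independent forms $\pi_{ij},\pi_{jl},\pi_{li}$. So the $z_i$ are constant. By (18), $d(\sum z_ie_ie_i^{\mathsf T})=\pi=dY$, and therefore

$$\sum_iz_ie_ie_i^{\mathsf T}=C+Y$$

with constant $C$. By analyticity, $C+Y$ has the simple spectrum $\{z_i\}$ throughout $\mathcal B$, including at $\Sigma=0$. Differentiating its eigenvalues at $\Sigma=0$ gives (12), which forces $\mu_i(0)\ne0$. So $V$ is of type (E).

**The spherical case, $r=n-1$.** Let the sphere have centre $o$ and radius $\rho$. By analyticity it contains $f(\mathcal B)$, so $\rho=|o|$. With $e_0=(f-o)/\rho$, equations (14) and (16) become

$$\omega_{i0}=-\eta_i/\rho,\qquad \nu_i=\sigma_i\eta_i+\tfrac2\rho\,d\Sigma(e_i,e_0),\qquad \sigma_i-\sigma_j=2(z_i-z_j)/\rho^2 .$$

Thus $z_0=z_i-\frac12\rho^2\sigma_i$ does not depend on $i$. Define

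$$K=\sum_iz_ie_ie_i^{\mathsf T}+\tfrac\rho2(\mu e_0^{\mathsf T}+e_0\mu^{\mathsf T})+z_0\,e_0e_0^{\mathsf T}.$$

Using (18), we compute

$$dK(e_i,e_j)=\delta_{ij}\,dz_i+\pi_{ij}+\tfrac12(\mu_i\eta_j+\mu_j\eta_i)=\delta_{ij}\,dz_i+d\Sigma(e_i,e_j),$$

$$dK(e_i,e_0)=\tfrac\rho2\nu_i+(z_0-z_i)\eta_i/\rho=d\Sigma(e_i,e_0).$$

Hence $d(K-\Sigma)=\sum_idz_i\,e_ie_i^{\mathsf T}+\chi\,e_0e_0^{\mathsf T}$ for some 1-form $\chi$.

This form is closed. The $(e_i,e_0)$-component of its exterior derivative gives $(dz_i-\chi)\wedge\eta_i=0$, so $dz_i-\chi=t_i\eta_i$. By (18), $t_i\eta_i-t_j\eta_j$ is a multiple of $\pi_{ij}$, so every $t_i$ vanishes. As $z_1=0$, we get $\chi=dz_i=0$.

Therefore $K=C+\Sigma$ with constant $C$, and $(C+\Sigma)|_{(f-o)^\perp}$ has the constant simple spectrum $\{z_i\}$. This extends to $\mathcal B$, and (12) at $\Sigma=0$ again forces $\mu_i(0)\ne0$. So $V$ is of type (S).

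Orthogonal sums of isochronous potentials are isochronous. Together with Theorems 3.3 and 4.1, this establishes the main result.

**Theorem 5.1.** *Let $n\ge1$, and let $V=\frac12|q|^2+O(3)$ be real-analytic near $0\in\mathbf R^n$. The following are equivalent.*

1. *$V$ shares its BG-normal form, to all degrees, with the harmonic oscillator.*
2. *$V$ is isochronous.*
3. *$V$ has the form (11), and every $T_\Sigma$ is orthogonally decomposable in the sense of Lemma 2.2.*
4. *For some orthogonal decomposition $\mathbf R^n=E_1\oplus\dots\oplus E_k$, $V$ is a sum of potentials on the $E_j$, each of type (R), (P), (E) or (S).*

### 5.5. Homogeneous perturbations

Uwano's two theorems are recovered as follows. Let $V=\frac12|q|^2+P$, with $P$ homogeneous of odd degree $d\ge3$. The recursion for Lemma 2.1 gives

$$\Theta=-P/d+O(d+2),\qquad U=\tfrac12|X|^2-\frac{2d-1}{2d^2}|\nabla P|^2+O(2d).$$

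With $N=d-1$, the condition on $R$ in Theorem 3.3 says that the homogeneous map $f$ attached to $-P/d$ has vanishing associator.

For $d=3$, Lemma 2.2 applies directly. For $d\ge5$ we have $T_0=0$, so only blocks of type (R) occur in Theorem 5.1. Homogeneity of $T_{u\mathbf 1}=g(u)e(u)^{\otimes3}$ then makes each $e(u)$ constant. The converse is immediate from Lemma 2.2.

**Corollary 5.2.** *In any dimension, $\frac12|q|^2+P$ shares its BG-normal form up to degree $2d-2$ with a homogeneous perturbation $Q$ of that degree if and only if $P=\sum_ic_i\langle e_i,q\rangle^d$ with orthonormal $e_i$. In that case $Q=-\frac{2d-1}{2d^2}|\nabla P|^2$.*

For $n=2$ this is the theorem of Uwano (2003), and for $n=2$, $d=3$ it is that of Uwano (2000).

## 6. Concluding remarks

**(1)** For a homogeneous perturbation, sharing the normal form forces Cartesian separability. Theorem 4.1 shows that this conclusion fails for general potentials, even when the normal forms agree to all degrees. Integrability survives: by Bochner's theorem, every potential in Theorem 5.1 has $2n-1$ independent analytic integrals. Which of them have further integrals quadratic in the momenta is not decided here.

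**(2)** The matrices $C-bm^{\mathsf T}-mb^{\mathsf T}-s\,mm^{\mathsf T}$ are the special conformal Killing tensors of Euclidean space (Crampin 2003). In the plane they generate the coordinate systems of the Bertrand-Darboux theorem. Here they act on the variable $m$ rather than on $q$. Isospectral low-rank perturbations of a symmetric matrix are familiar from Moser (1980), where they describe invariant tori of integrable systems.

**(3)** For $s=1$, the equation defining (P) involves only the symmetrized product of $q+b$ and $m-X+b$, so the latter is homogeneous of degree $-1$ in $q+b$. Then $V$ equals $\frac18|q+b|^2$ plus a function homogeneous of degree $-2$ in $q+b$, up to a constant. These members are of the polar-separable kind studied by Gonera and Kaszubska (2013) and Gonera and Gonera (2019).

**(4)** Theorem 3.3 treats normal forms that are harmonic below degree $2N$, and such statements do not depend on the choice of normalizing transformation. Coincidence of two normal forms beyond their first non-trivial term does depend on that choice and is not treated. Anisotropic resonances are not treated either.

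## Appendix. Proof of Lemma 3.2

Put $k=N-2$. At $y=0$ we have $\phi=0$, while $\overline P(x,0)$ is a positive multiple of $P(x)$. Hence $P=0$, and $\int_{|w|\le1}\phi\,dw=0$ for all $x,y$.

**Step I: restriction to a plane.** Fix a plane with orthonormal basis $a,b$. For symmetric matrices $\Sigma$ supported on this plane, put $g(\Sigma)=R^{(k)}_\Sigma(a,b,a,b)$. Take independent $x,y$ in the plane and let $B=(x\ \ y)$. Then

$$\phi(w)=(\det B)^2\,g\big(B(\mathbf 1-ww^{\mathsf T})B^{\mathsf T}\big),$$

so that

$$\int_{|w|\le1}g\big(B(\mathbf 1-ww^{\mathsf T})B^{\mathsf T}\big)\,dw=0\qquad\text{for all }B\in GL_2(\mathbf R). \tag{A1}$$

The homogeneous polynomials of degree $k$ satisfying (A1) form a $GL_2$-submodule. The space of all such polynomials on symmetric $2\times2$ matrices is a direct sum of inequivalent irreducible modules, with highest weight vectors $\Sigma_{11}^{k-2j}(\det\Sigma)^j$ for $0\le2j\le k$ (Fulton and Harris 1991, lecture 11).

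A non-zero submodule contains one of these vectors. Each of them is positive on positive definite matrices and therefore violates (A1). Hence $g=0$, which yields

$$R^{(k)}_{xx^{\mathsf T}+yy^{\mathsf T}}(x,y,x,y)=0\qquad\text{for all }x,y\in\mathbf R^n. \tag{A2}$$

**Step II: from planes to $\mathbf R^n$.** Regard $R^{(k)}$ as a Euclidean tensor, and let $\mathcal S$ be the span of the tensors

$$\Lambda(x,y)=(x\wedge y)^{\otimes2}\otimes(xx^{\mathsf T}+yy^{\mathsf T})^{\otimes k}.$$

Equation (A2) says that $R^{(k)}$ is orthogonal to $\mathcal S$.

Every symmetric tensor is a linear combination of powers of vectors. The Taylor polynomial of $T_\Sigma$ of degree $k$ is therefore a finite sum $\sum_\nu\varphi_\nu\,x_\nu^{\otimes3}$, where $\varphi_\nu$ is a monomial in $\Sigma(x_\nu,x_\nu)$. Up to degree $k$, the definition of $R$ gives

$$R=\tfrac12\sum_{\nu,\nu'}\varphi_\nu\varphi_{\nu'}\,\langle x_\nu,x_{\nu'}\rangle\,(x_\nu\wedge x_{\nu'})^{\otimes2}.$$

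So $R^{(k)}$ is a combination of terms $\Sigma(x,x)^j\,\Sigma(y,y)^{k-j}(x\wedge y)^{\otimes2}$. Each such term is, up to a non-zero factor, a coefficient of the polynomial $t\mapsto\Lambda(tx,y)$, and hence lies in $\mathcal S$.

Thus $R^{(k)}$ lies in $\mathcal S$ and is orthogonal to $\mathcal S$, so $R^{(k)}=0$. ∎
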